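# Optimal Auction Design with Risk-Averse and Asymmetric Bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the revenue-maximizing auction for bidders with constant absolute risk aversion and independent private values. The bidders may differ in their value distributions and in their degrees of risk aversion, and no regularity condition is imposed. The optimal mechanism is essentially unique. It is a first-price auction in which each bidder also pays a fee that depends on his report. Bids are compared without handicaps. We give formulas for the bids, the winning probabilities, and the fees in terms of a family of monopoly pricing problems. This extends the solution of Matthews (1983), for identical bidders and regular distributions, to the class of distributions treated by Myerson (1981). (JEL D44, D81, D82)

## 1. Introduction

Two kinds of firms compete in the timber auctions of the U.S. Forest Service: mills, which have manufacturing capacity, and loggers, which do not. Their values for a tract are distributed differently (Athey, Levin, and Seira, 2011), and the government sets some sales aside for small firms (Athey, Coey, and Levin, 2013). Bids in timber auctions also show evidence of risk aversion (Lu and Perrigne, 2008). A seller in this market faces bidders who are both unequal and averse to risk.

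Auction theory has treated these two features separately. Myerson (1981) solves the seller's problem for risk-neutral bidders with asymmetric and possibly irregular distributions. Matthews (1983) and Maskin and Riley (1984) allow for risk aversion, but they take the bidders to be identical and impose conditions under which local incentive constraints suffice. To our knowledge, no solution is known without these restrictions, even under constant absolute risk aversion (CARA).

This paper gives the solution for CARA bidders. Values are independent, and each has an arbitrary positive density on a bounded interval. Each bidder has his own coefficient of risk aversion. The seller may use any mechanism that is Bayesian incentive compatible and interim individually rational.

The difficulty is that revenue equivalence fails. By leaving a bidder exposed to risk, the seller makes it less attractive for higher types to imitate him, but she must pay him a risk premium. Revenue is therefore nonlinear in the allocation. Nor is incentive compatibility equivalent to monotonicity of the winning probability, so Myerson's ironing does not apply.

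Theorem 1 shows that the optimal mechanism is a first-price auction with fees. A bidder's report determines a bid and a fee. He pays the fee, which may be negative, whether or not he wins. The highest positive bid wins and is paid. Ties, including the decision whether to sell when all bids are zero, are resolved by a lottery that depends on the reports.

The bids are computed in two steps. First, for each bidder and each number $c$, we solve in closed form the problem of selling to that bidder alone when the good costs $c$ to supply. This gives each type a demand for winning probability. Second, for each $c$, we find the set of types whose total demand most exceeds what one good can provide. A type bids the value of $c$ at which he leaves this set.

With one bidder, the seller offers lottery tickets, and her revenue is an integral of monopoly profits. Theorem 2 gives comparative statics. Revenue rises when any one bidder becomes stronger or more risk averse. If all supports start at zero, each bidder is excluded below a threshold that does not depend on his rivals.

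### Related Literature

The closest paper is Matthews (1983). For identical CARA bidders and regular distributions, he shows that the optimal scheme is a modified first-price auction with bid-dependent fees, in which low types are served only with some probability. The format and the formulas in that case are due to him. Maskin and Riley (1984) characterize optimal auctions for identical bidders with more general utility functions, under further assumptions. Moore (1984) studies the role of global incentive constraints in this problem. We retain CARA utility and remove both symmetry and regularity.

Later work considers other preferences or other questions. Gershkov et al. (2022) solve the symmetric problem for non-expected-utility bidders with constant risk aversion, and Andreyanov, Krasikov, and Suzdaltsev (2026) take up its asymmetric version. That class does not contain risk-averse expected utility. Chawla et al. (2018) study a buyer who weights probabilities, and Nikolova, Pountourakis, and Yang (2018) study risk-loving bidders. In a related one-buyer model, Siedner (2020) obtains necessary conditions and solves a regular case. Fu, Hartline, and Hoy (2013) give approximation guarantees for capped linear utility. For finite type spaces, Alaei et al. (2012) give an algorithmic reduction of auction problems with general preferences to one-bidder problems.

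Our proof uses three established tools. The first is the demand-profile method of nonlinear pricing, which prices each marginal unit separately (Goldman, Leland, and Sibley, 1984; Wilson, 1993). This method ordinarily needs a distributional assumption. We show that under CARA it never does. The second is the characterization of feasible interim allocations due to Border (1991), in the asymmetric form of Mierendorff (2011). The third is the level-set method for separable concave optimization over a polymatroid (Fujishige, 1980; Groenevelt, 1991). Our objective is not separable across types, because incentive constraints link them, so this method needs a new justification here.

## 2. Model

**Setting.** A risk-neutral seller has one good, which is worth nothing to her. There are $n\ge1$ bidders. Bidder $i$ privately knows his value $v_i$. Values are independent, and $v_i$ has a distribution $F_i$ with a strictly positive density $f_i$ on $[a_i,b_i]$, where $0\le a_i<b_i<\infty$.

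Let $W_i\in\{0,1\}$ indicate whether bidder $i$ wins, and let $t_i\in\mathbb R$ be his payment. His utility is
$$-\exp\big(-r_i(W_iv_i-t_i)\big),$$
where the coefficient $r_i>0$ is commonly known. If he does not participate, then $W_i=t_i=0$.

**Discussion.** The densities need not be continuous, and virtual values need not be monotone. The coefficients $r_i$ may be arbitrarily large. As in Matthews (1983) and Maskin and Riley (1984), losers may be charged or subsidized.

**Mechanisms.** By the revelation principle, we consider direct mechanisms. A mechanism measurably assigns to each profile of reports a joint distribution of $(W_i,t_i)_{i=1}^n$ with $\sum_iW_i\le1$. In particular, payments may be random. A mechanism is *feasible* if, when the others report truthfully, every type of every bidder finds it optimal to participate and report truthfully. It is *optimal* if it maximizes $\mathbb E\sum_it_i$ among feasible mechanisms.

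## 3. Seller's Program

We first rewrite the constraints in quasilinear form. When discussing one bidder, we drop his index.

Suppose that the bidder reports $v$ and the others are truthful. Define
$$T(v)=\frac1r\log\mathbb E[e^{rt}\mid v],\qquad X(v)=\frac{\mathbb E[We^{rt}\mid v]}{\mathbb E[e^{rt}\mid v]}.\tag{1}$$
Participation implies $\mathbb E[e^{rt}\mid v]\le e^{rb}$. Hence these quantities are finite, and expected revenue is well defined in $[-\infty,\infty)$. We call $X(v)\in[0,1]$ the *risk-adjusted winning probability*.

The certainty equivalent of receiving $v$ with probability $x$ is
$$V(x,v)=-\frac1r\log\big(1-x+xe^{-rv}\big).$$
Its partial derivatives are
$$m(x,v):=V_x(x,v)=\frac{1-e^{-rv}}{r(1-x+xe^{-rv})},\qquad w(x,v):=V_v(x,v)=\frac{xe^{-rv}}{1-x+xe^{-rv}}.$$

By (1), the certainty equivalent of type $v$ from reporting $v'$ is $V(X(v'),v)-T(v')$. The seller therefore maximizes expected revenue subject to the following constraints, for each bidder and all $v,v'\in[a,b]$:
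$$U(v):=V(X(v),v)-T(v)\ \ge\ V(X(v'),v)-T(v'),\tag{IC}$$
$$U(v)\ge0.\tag{IR}$$
The true winning probability $Q(v)=\mathbb E[W\mid v]$ does not appear in these constraints. It matters only for revenue and for the requirement that at most one bidder win.

## 4. Benchmarks

Two familiar cases help to interpret the solution.

**Risk-neutral bidders.** In the limit $r=0$, we have $X=Q$ and $V(x,v)=xv$. Myerson's auction ranks the bidders by ironed versions of their virtual values
$$\psi_i(v)=v-\frac{1-F_i(v)}{f_i(v)}.$$
This auction has a deterministic, dominant-strategy implementation, so its revenue remains attainable under risk aversion.

**Full insurance.** Suppose that the seller removes all risk from each truthful bidder, so that $Wv-t$ is constant given $v$. Then (1) gives $w(X(v),v)=Q(v)$, and the envelope theorem gives $U'=Q$ almost everywhere. Information rents are as under risk neutrality, and revenue is at most $\mathbb E\max\{0,\psi_1,\dots,\psi_n\}$. With regular distributions, full insurance therefore cannot improve on Myerson's auction, as Maskin and Riley (1984) observed in the symmetric case.

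## 5. Solving for the Optimal Auction

We bound revenue by charging the seller an artificial cost for serving each type. We then find costs at which the bound is attained. These costs will be the bids.

### 5.1 Demand-profile approach

A *cost schedule* for a bidder is an $F$-integrable function $z\colon[a,b]\to[0,\infty)$. For $p\in[a,b]$ and $x\in[0,1)$, let
$$\Gamma^z(p,x)=\int_p^b\big[m(x,p)-m(x,z(v))\big]\,dF(v),\qquad \Pi(z)=\int_0^1\max_{p\in[a,b]}\Gamma^z(p,x)\,dx.$$
Thus $\Gamma^z(p,x)$ is a monopoly profit. It comes from selling the $x$-th unit of risk-adjusted probability to all types above $p$, with the price and the cost both measured through $m(x,\cdot)$.

**Lemma 1 (Revenue bound).** *For every profile $z=(z_1,\dots,z_n)$ of cost schedules, the revenue of every feasible mechanism is at most*
$$\Phi(z)=\mathbb E\max_iz_i(v_i)+\sum_{i=1}^n\Pi_i(z_i).$$

The proof starts from Jensen's inequality. For any number $c$,
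$$\mathbb E[t-cW\mid v]\ \le\ \frac1r\log\mathbb E[e^{r(t-cW)}\mid v]\ =\ T(v)-V(X(v),c).\tag{2}$$
The right side is the profit in a nonlinear pricing problem with quantity $X$ and cost function $V(\cdot,c)$. Equality holds exactly when the bidder pays a fixed fee, plus $c$ if he wins.

The bound chooses a price separately for each unit $x$. To fit together into a menu, later units must be sold to fewer types. The next result shows that they always are.

**Lemma 2 (Monotone prices).** *Let $z$ be a cost schedule and let $0\le x<x'<1$. Every maximizer of $\Gamma^z(\cdot,x)$ is weakly below every maximizer of $\Gamma^z(\cdot,x')$. If $z$ is constant, this also holds for $x'=1$.*

The reason is the identity $m_x=rm^2$. Whenever two prices yield equal profit, an increase in $x$ favors the higher price by an amount proportional to a variance. Lemma 2 implies that the maximizer is unique for all but countably many $x$.

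Let $p^z(x)$ be the largest maximizer of $\Gamma^z(\cdot,x)$. Writing $|\cdot|$ for the Lebesgue measure of a set, define
$$X^z(v)=\big|\{x\in[0,1):p^z(x)<v\}\big|,\qquad D^z(v)=w\big(X^z(v),z(v)\big),\tag{3}$$
$$\varphi^z(v)=\int_0^{X^z(v)}\big[m(x,p^z(x))-m(x,z(v))\big]\,dx.\tag{4}$$
We call $D^z(v)$ the *demand* of type $v$ and $\varphi^z(v)$ his *fee*. The demand is the true winning probability that corresponds to $X^z(v)$ when winning raises his payment by $z(v)$.

A profile $z$ *clears the market* if some allocation rule has two properties:

- its interim winning probabilities are $D_i^{z_i}$, for every $i$;
- almost surely, whenever $\max_iz_i(v_i)>0$, it awards the good to a bidder attaining this maximum.

**Lemma 3 (Market clearing).** *The function $\Phi$ has a minimizer in which each $z_i$ is weakly increasing on $(a_i,b_i)$. A profile minimizes $\Phi$ if and only if it clears the market. For any such profile, the associated allocation rule and the payments $t_i=\varphi_i^{z_i}(v_i)+z_i(v_i)W_i$ form an optimal mechanism, with revenue $\Phi(z)$.*

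### 5.2 Optimal auction

We now express a market-clearing profile in terms of the primitives. Identify a number $c\ge0$ with the constant cost schedule. Then $p_i^c(x)$ is the largest solution of
$$\max_{p\in[a_i,b_i]}\ (1-F_i(p))\,\frac{e^{-r_ic}-e^{-r_ip}}{1-x+xe^{-r_ip}},\tag{5}$$
and (3) gives the demand $D_i^c$. This demand depends only on $F_i$, $r_i$, and $c$.

For a vector of cutoffs $\tau\in\prod_i[a_i,b_i]$, define the *excess demand*
$$E^c(\tau)=\sum_{i=1}^n\int_{\tau_i}^{b_i}D_i^c(v)\,dF_i(v)-\Big(1-\prod_{i=1}^nF_i(\tau_i)\Big).\tag{6}$$
The first term is the demand of the types above the cutoffs. The second is the probability that at least one such type is present.

The function $E^c$ is continuous and supermodular, so it has a componentwise largest maximizer (Topkis, 1978). Let $\tau(c)$ be this maximizer, with one convention: if its $i$-th component equals $a_i$ for some $i$, set $\tau(c)=(a_1,\dots,a_n)$. Define the *bid* of type $v$ of bidder $i$ by
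$$\beta_i(v)=\big|\{c\ge0:\tau_i(c)<v\}\big|.\tag{7}$$

**Theorem 1 (Optimal auction).** *The bids $\beta_i$ are well defined, bounded, and weakly increasing. Let $Q_i^*=D_i^{\beta_i}$ and $\varphi_i^*=\varphi_i^{\beta_i}$, as given by (3) and (4).*

*(a) Some allocation rule has interim winning probabilities $Q_i^*$ and almost surely awards the good to a highest bidder whenever the highest bid is positive. Together with the payments*
$$t_i=\varphi_i^*(v_i)+\beta_i(v_i)W_i,\tag{8}$$
*it is optimal. The optimal revenue is $\Phi(\beta)$.*

*(b) For almost every $v$, we have $Q_i^*(v)=D_i^c(v)$ at $c=\beta_i(v)$.*

*(c) Every optimal mechanism has interim winning probabilities $Q_i^*$ almost everywhere. Almost surely, its payments satisfy (8) and it awards the good to a highest bidder whenever the highest bid is positive.*

We comment on the allocation and then on the payments.

The seller does not handicap any bidder when comparing bids. To see why, recall that a bidder's incentives depend only on $(X,T)$. Holding this pair fixed, the seller can vary an interior winning probability by adjusting the two payments. Her marginal revenue from doing so is the difference between the payments upon winning and upon losing, which is the bid. She therefore moves probability toward the highest bid. Asymmetries affect which bids and fees each bidder is offered, and how ties are broken.

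Insurance is incomplete. Demand $D_i^c(v)$ vanishes when $v\le c$, so (b) implies that almost every type who may win bids strictly less than his value. By the envelope theorem and identity (10) below, his certainty equivalent is
$$\int_{a_i}^vw_i\big(Q_i^*(s),\,s-\beta_i(s)\big)\,ds.$$
The integrand is below $Q_i^*(s)$ for almost every $s$ with $0<Q_i^*(s)<1$. This gap is the saving in information rent from exposing type $s$ to risk.

### 5.3 Special cases

With one bidder, the bid is zero and the fee does all the screening.

**Corollary 1 (One bidder).** *If $n=1$, the optimal revenue is*
$$\int_0^1\max_{p\in[a,b]}\frac{(1-F(p))(1-e^{-rp})}{r(1-x+xe^{-rp})}\,dx.$$
*It is attained by a menu of lottery tickets. The ticket that delivers the good with probability $x$ costs $\int_0^xm(y,p^0(y))\,dy$, whatever the outcome.*

The marginal type rises from a maximizer of $(1-F(p))(1-e^{-rp})$ to a maximizer of $(1-F(p))(e^{rp}-1)$. Where $p^0$ jumps, the types that it skips buy the same ticket. No separate ironing step is needed.

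Next, suppose that a bidder's hazard rate is monotone. His demand is then elementary.

**Corollary 2 (Monotone hazard rate).** *Suppose that $f_i$ is continuous and $h_i=(1-F_i)/f_i$ is weakly decreasing. For $v\in(a_i,b_i)$ with $v>c$, the demand $D_i^c(v)$ is the projection onto $[0,1]$ of*
$$(1+\omega)\big(1-r_ih_i(v)\,\omega\big),\qquad\text{where }\omega=\frac1{e^{r_i(v-c)}-1}.$$
*If $a_i<\tau_i(c)<b_i$, then $D_i^c(\tau_i(c))=\prod_{j\ne i}F_j(\tau_j(c))$.*

For illustration, let values be uniform on $[0,1]$ and let $r=1$. A lone bidder is excluded below approximately $0.443$ and is served with certainty above approximately $0.567$. With two such bidders,
$$\beta(v)=\max\{0,\ v-\log(1+1/\omega)\},\qquad\text{where }\omega>0\text{ solves }\omega-\frac1\omega=\frac v{1-v}.$$
Types between approximately $0.443$ and $0.489$ bid zero and are rationed. Higher types win whenever they have the higher value.

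### 5.4 Comparison with other optimal auctions

Under risk neutrality, a type's demand drops from one to zero when $c$ passes his ironed virtual value. That number can serve as his bid against any rivals. Under risk aversion, demand can decline gradually, as in Corollary 2. Competition determines where on this curve a type is served, so his bid depends on his rivals.

Myerson's allocation can be implemented with many payment rules. Theorem 1(c) shows that any positive degree of risk aversion selects one. The index that ranks the bidders must be the amount that the winner pays on top of his fee.

For the preferences studied by Gershkov et al. (2022), the optimal auction insures bidders fully. Those bidders are averse to risk at first order. An expected-utility bidder requires only a second-order premium for a small risk, while the resulting saving in information rent is of first order.

### 5.5 Comparative statics

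**Theorem 2 (Comparative statics).**

*(a) The optimal revenue is weakly increasing in each $F_i$ with respect to first-order stochastic dominance.*

*(b) The optimal revenue is weakly increasing in each $r_i$.*

*(c) Suppose that $a_j=0$ for all $j$. Let $\rho_i$ be the largest maximizer of $(1-F_i(p))(1-e^{-r_ip})$. For almost every $v$, we have $Q_i^*(v)>0$ if and only if $v>\rho_i$. The threshold $\rho_i$ is weakly decreasing in $r_i$ and is weakly below every maximizer of $p(1-F_i(p))$.*

The threshold $\rho_i$ is the price that the seller would post to bidder $i$ if she shared his aversion to risk. A more risk-averse bidder is excluded less often because the seller can serve his low types with small probability while conceding little rent to his high types.

## 6. Conclusion

For CARA bidders with independent private values, the optimal mechanism is a first-price auction with fees, however the bidders differ. Its bids follow from the monopoly problems (5) and the cutoff problems (6).

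The argument relies on constant absolute risk aversion, which allows each contract to be summarized by the pair $(X,T)$. We do not solve the problem for other utility functions or for privately known coefficients of risk aversion.

## Appendix A. Proofs

### A.1 Preliminaries

Direct computation gives
$$m_x=rm^2,\qquad m_v=w_x=\frac{e^{-rv}}{(1-x+xe^{-rv})^2}>0,\qquad |\partial_v\log m_v|\le r.\tag{9}$$
We also use the following facts.

- We have $\int_0^1m(x,v)\,dx=v$ and $\int_0^1m_v(x,v)\,dx=1$.
- For $v\ge0$ and $x<1$, we have $0\le m\le1/(r(1-x))$ and $m_v\le(1-x)^{-2}$.
- The map $w(\cdot,v)$ is an increasing bijection of $[0,1]$. If $0<x<1$, then $w(x,\cdot)$ is strictly decreasing.

Substitution gives
$$V\big(w(x,c),v-c\big)=V(x,v)-V(x,c).\tag{10}$$
Put $q=w(x,c)$. Differentiating (10) in $x$ shows that
$$\Gamma^c(p,x)=w_x(x,c)\,(1-F(p))\,m(q,p-c).$$
At a point $p>c$ where $F$ is differentiable, $\partial_p\Gamma^c(p,x)$ therefore has the sign of
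$$r(1-F(p))-F'(p)\Big[(1-q)\big(e^{r(p-c)}-1\big)+q\big(1-e^{-r(p-c)}\big)\Big].\tag{11}$$
The bracket is strictly increasing in $p$ and strictly decreasing in $q$.

Since $\Gamma^c(b,x)=0$ and $p^c(x)$ is the largest maximizer, $p^c(x)<b$ implies $p^c(x)>c$. Hence $D^c(v)=0$ for $v\le c$.

Finally, $\Pi\ge0$, and for cost schedules $z'\le z$ the definition of $\Pi$ gives
$$0\le\Pi(z')-\Pi(z)\le\mathbb E[z-z'].\tag{12}$$

### A.2 Proof of Lemma 1

Fix a bidder and a pair $(X,T)$ satisfying (IC) and (IR). Since $m_v>0$, (IC) implies that $X$ is weakly increasing. Since $0\le w\le1$, the envelope theorem (Milgrom and Segal, 2002) gives
$$U(v)=U(a)+\int_a^vw(X(s),s)\,ds.$$
Let $\tilde p(x)=\inf\{s:X(s)>x\}$, with $\inf\varnothing=b$. Write $w(X(s),s)=\int_0^{X(s)}m_v(x,s)\,dx$ and change the order of integration. This gives
$$U(v)=U(a)+\int_0^{X(v)}\big[m(x,v)-m(x,\tilde p(x))\big]\,dx,$$
and hence
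$$T(v)=\int_0^{X(v)}m(x,\tilde p(x))\,dx-U(a).\tag{13}$$
Changing the order of integration again,
$$\mathbb E\big[T(v)-V(X(v),z(v))\big]=\int_0^1\Gamma^z(\tilde p(x),x)\,dx-U(a)\ \le\ \Pi(z).\tag{14}$$

Now consider a feasible mechanism. Its revenue is
$$\mathbb E\sum_iz_i(v_i)W_i+\sum_i\mathbb E\big[t_i-z_i(v_i)W_i\big].$$
The first term is at most $\mathbb E\max_iz_i(v_i)$. By (2) and (14), the second is at most $\sum_i\Pi_i(z_i)$. ∎

### A.3 Proof of Lemma 2

Suppose, to the contrary, that $s<s'$, where $s'$ is a maximizer at $x$ and $s$ is a maximizer at $x'$. Let
$$\Delta(y)=\Gamma^z(s,y)-\Gamma^z(s',y).$$
Then $\Delta(x)\le0\le\Delta(x')$.

Draw $v$ from $F$ conditional on $v\ge s$. Set $Z=z(v)$ if $v<s'$ and $Z=s'$ otherwise. Then
$$\Delta(y)=(1-F(s))\big(m(y,s)-\mathbb E\,m(y,Z)\big).$$
For $y\in[x,x']$, the variable $m(y,Z)$ is uniformly bounded, because either $x'<1$ or $Z$ is bounded. So $\Delta$ is continuously differentiable there. By (9), at any zero $y$ of $\Delta$,
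$$\Delta'(y)=r(1-F(s))\big(m(y,s)^2-\mathbb E[m(y,Z)^2]\big)=-r(1-F(s))\operatorname{Var}m(y,Z).$$

If $Z$ is not almost surely constant, then $\Delta'<0$ at every zero of $\Delta$. Hence $\Delta(x)\le0$ implies $\Delta(x')<0$, a contradiction.

If $Z$ is almost surely equal to a constant $\zeta$, then $\Delta$ has the sign of $s-\zeta$ throughout, so $\zeta=s$. Since $s'\ne s$, this requires $s'=b$ and $z=s$ almost everywhere on $[s,b]$. Then $\Gamma^z(s,x')=0$, while every price in $(s,b)$ gives a positive value. This contradicts the optimality of $s$. ∎

### A.4 Proof of Lemma 3

We use Border's theorem in the following form (Mierendorff, 2011). Given measurable functions $Q_i\colon[a_i,b_i]\to[0,1]$, some allocation rule has these interim winning probabilities if and only if, for all measurable sets $S_i\subseteq[a_i,b_i]$,
$$\sum_i\int_{S_i}Q_i\,dF_i\le\Pr(v_i\in S_i\text{ for some }i).\tag{15}$$

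Here and in the definition of market clearing, it is enough to match the interim probabilities outside null sets. Indeed, when only bidder $i$ reports in his null set, award him the good with probability $Q_i(v_i)$ and otherwise keep it. When several bidders do so, keep it. The probabilities then match everywhere.

**Market clearing implies optimality.** Let $z$ clear the market, and use the stated payments. For one bidder, (3) gives
$$1-D^z+D^ze^{rz}=e^{rV(X^z,z)}.$$
So the pair defined by (1) is
$$X=X^z,\qquad T(v)=\varphi^z(v)+V(X^z(v),z(v))=\int_0^{X^z(v)}m(x,p^z(x))\,dx.$$
The certainty equivalent of type $v$ from reporting $v'$ is therefore
$$\int_0^{X^z(v')}\big[m(x,v)-m(x,p^z(x))\big]\,dx.$$
By Lemma 2, $p^z$ is weakly increasing. The integrand is thus positive for $x<X^z(v)$ and nonpositive for $x>X^z(v)$. This proves (IC) and (IR).

Fubini's theorem gives $\mathbb E\varphi^z=\Pi(z)$. Market clearing gives $\sum_iz_iW_i=\max_iz_i$ almost surely. Revenue is therefore $\Phi(z)$. By Lemma 1, the mechanism is optimal and $z$ minimizes $\Phi$.

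**Existence of a minimizer.** Replace each $z_i$ by the weakly increasing function with the same distribution under $F_i$. By independence, $\mathbb E\max_iz_i$ is unchanged. Each integral $\int_p^{b_i}m_i(x,z_i)\,dF_i$ weakly increases, so $\Pi_i$ weakly decreases. Hence there is a minimizing sequence $z^k$ of weakly increasing profiles.

Since $\Pi_i\ge0$, the means $\mathbb Ez_i^k$ are bounded by some $C$. Thus $z_i^k(v)\le C/(1-F_i(v))$. By Helly's selection theorem, a subsequence converges pointwise on each $(a_i,b_i)$ to a weakly increasing profile $z$. By Fatou's lemma, $z$ is integrable and
$$\mathbb E\max_iz_i\le\liminf_k\mathbb E\max_iz_i^k.$$

For each bidder and each $x<1$, bounded convergence gives $\Gamma^{z^k}(\cdot,x)\to\Gamma^z(\cdot,x)$ uniformly. The maxima lie in $[0,m(x,b)]$, and this upper bound is integrable in $x$. So $\Pi(z^k)\to\Pi(z)$, and $z$ is a minimizer.

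**The derivative of $\Pi$.** Fix a bidder. Let $\eta$ be bounded and measurable, with $z+\varepsilon\eta\ge0$ for all $\varepsilon\in[0,1]$. We claim that
$$\lim_{\varepsilon\downarrow0}\frac{\Pi(z+\varepsilon\eta)-\Pi(z)}{\varepsilon}=-\mathbb E[D^z\eta].\tag{16}$$
For fixed $x<1$, uniformly in $p$,
$$\Gamma^{z+\varepsilon\eta}(p,x)=\Gamma^z(p,x)-\varepsilon\int_p^bm_v(x,z)\,\eta\,dF+O(\varepsilon^2).$$
For almost every $x$, the maximizer of $\Gamma^z(\cdot,x)$ is unique, so the perturbed maximizers converge to it. The maximum then has right derivative $-\int_{p^z(x)}^bm_v(x,z)\eta\,dF$.

By (9), the difference quotients are bounded by $\|\eta\|_\infty e^{r\|\eta\|_\infty}\mathbb E\,m_v(x,z)$, which is integrable in $x$. Dominated convergence and Fubini's theorem show that the limit in (16) is
$$-\mathbb E\Big[\eta(v)\int_0^{X^z(v)}m_v(x,z(v))\,dx\Big]=-\mathbb E[D^z\eta].$$

**Minimizers clear the market.** Let $z$ minimize $\Phi$, and write $D_i=D_i^{z_i}$.

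First perturb $z$ in the direction $\eta_i=\mathbf 1_{S_i}$. This raises $\mathbb E\max_iz_i$ by at most $\varepsilon\Pr(v_i\in S_i\text{ for some }i)$. By (16) and minimality, the functions $D_i$ satisfy (15). Choose an allocation rule that implements them.

Next take $\eta_i=-\min\{z_i,K\}$ for some $K>0$. The map $y\mapsto y-\varepsilon\min\{y,K\}$ is weakly increasing, so $\max_iz_i$ falls by exactly $\varepsilon\min\{\max_iz_i,K\}$. Minimality gives
$$\sum_i\mathbb E\big[D_i\min\{z_i,K\}\big]\ge\mathbb E\min\{\max_iz_i,K\}.$$
Letting $K\to\infty$ yields $\mathbb E\sum_iz_iW_i\ge\mathbb E\max_iz_i$. The reverse inequality holds pointwise. Hence $\sum_iz_iW_i=\max_iz_i$ almost surely, and $z$ clears the market. ∎

### A.5 Proof of Theorem 1

We select a minimizer $z$ of $\Phi$ and show that it equals $\beta$ almost everywhere.

**Selecting a minimizer.** Infima and suprema of $z_i$ are taken over $(a_i,b_i)$. A maximum over no rivals is zero. We choose a weakly increasing minimizer such that, for some $\ell\ge0$ and every $i$,
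$$\inf z_i=\ell,\qquad \sup z_i\le\max_{j\ne i}\sup z_j.\tag{17}$$

Start with the minimizer from Lemma 3. At most one bidder $i$ violates the second condition. Let $k=\max_{j\ne i}\sup z_j$ and replace his schedule by $\min\{z_i,k\}$. This lowers the expected maximum by $\mathbb E(z_i-k)_+$. By (12), it raises $\Pi_i$ by no more than that amount.

Next put $\ell=\max_j\inf z_j$ and replace every $z_i$ by $\max\{z_i,\ell\}$. The maximum is unchanged, and no $\Pi_i$ increases. The resulting minimizer satisfies (17).

We make one further choice. If some constant profile $(c,\dots,c)$ minimizes $\Phi$, we take $z$ to be the smallest such profile. It exists by (12), and it satisfies (17). For $n=1$ it is zero, by the first replacement above.

Write $p_i$, $X_i$, and $Q_i$ for $p_i^{z_i}$, $X_i^{z_i}$, and $D_i^{z_i}$. Fix an allocation rule that clears the market at $z$.

**Higher costs require higher risk-adjusted probabilities.** Let $Z_{-i}=\max_{j\ne i}z_j(v_j)$. Market clearing implies that, outside a null set of types $v$,
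$$\Pr(Z_{-i}<z_i(v))\le Q_i(v)\le\Pr(Z_{-i}\le z_i(v)).\tag{18}$$
For such types, independence and (17) give
$$z_i(v)>\ell\ \Rightarrow\ Q_i(v)>0,\qquad z_i(v)<\sup z_i\ \Rightarrow\ Q_i(v)<1.\tag{19}$$

Take two such types with $z_i(v)<z_i(v')$. By (18) and (19), we have $Q_i(v)\le Q_i(v')$, $Q_i(v)<1$, and $Q_i(v')>0$. If $X_i(v)=X_i(v')=x$, then $0<x<1$. But then $w_i(x,\cdot)$ is strictly decreasing, which gives $Q_i(v)>Q_i(v')$, a contradiction. So $X_i(v)<X_i(v')$.

Since $z_i$ is monotone, we obtain the following property. *If $z_i$ is nonconstant on every neighborhood of $\sigma\in(a_i,b_i)$, then so is $X_i$. By (3), there is then a sequence $x_k\in[0,1)$ with $p_i(x_k)\to\sigma$.*

**Comparison with constant costs.** Fix a bidder and $c\ge0$. For $x<1$, let
$$G(s,x)=\Gamma^c(s,x)-\Gamma^z(s,x)=\int_s^b\big[m(x,z(v))-m(x,c)\big]\,dF(v).$$
Call $\sigma\in(a,b)$ a *crossing point* if $z\le c$ on $(a,\sigma)$, $z\ge c$ on $(\sigma,b)$, and $z$ is nonconstant on every neighborhood of $\sigma$. A crossing point maximizes $G(\cdot,x)$ for every $x<1$.

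Let $\sigma$ be a crossing point. Choose $x_k$ with $s_k:=p(x_k)\to\sigma$, and pass to a subsequence with $x_k\to x^*\in[0,1]$. For every $s\in[a,b]$,
$$\Gamma^c(s,x_k)\le\Gamma^z(s_k,x_k)+G(\sigma,x_k)=\Gamma^c(s_k,x_k)+G(\sigma,x_k)-G(s_k,x_k).$$
The last difference tends to zero because $z$ is bounded near $\sigma$. Since $\Gamma^c$ is continuous on $[a,b]\times[0,1]$, the point $\sigma$ maximizes $\Gamma^c(\cdot,x^*)$.

Now consider only those $x\in[0,1)$ at which $\Gamma^z(\cdot,x)$ and $\Gamma^c(\cdot,x)$ both have unique maximizers. This excludes countably many points. If $p(x)<\sigma$, then $x<x_k$ for large $k$, so $x\le x^*$. Lemma 2, or uniqueness if $x=x^*$, gives $p^c(x)\le\sigma$. The other direction is symmetric. Thus, for every crossing point $\sigma$,
$$p(x)<\sigma\ \Rightarrow\ p^c(x)\le\sigma,\qquad p(x)>\sigma\ \Rightarrow\ p^c(x)\ge\sigma.\tag{20}$$

Fix $v\in(a,b)$ at which $F$ is differentiable. If $p^c(x)=v$, then $v>c$ and (11) vanishes at $p=v$. This can happen for at most one $x$. We consider two cases.

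*Suppose that $z(v)\ge c$.* Let $\sigma=\inf\{s\in(a,b):z(s)\ge c\}\le v$, and take $x$ with $p(x)<v$.

- If $p(x)\ge\sigma$, then $G(\cdot,x)$ is weakly decreasing on $[p(x),b]$. Since $p(x)$ uniquely maximizes $\Gamma^z(\cdot,x)$, we get $p^c(x)\le p(x)$.
- If $p(x)<\sigma$, then $\sigma$ is a crossing point, and (20) gives $p^c(x)\le\sigma$.

Either way $p^c(x)\le v$. Hence $X^c(v)\ge X(v)$.

*Suppose that $z(v)\le c$.* Let $\sigma=\sup\{s\in(a,b):z(s)\le c\}\ge v$, and take $x$ with $p(x)\ge v$.

- If $p(x)\le\sigma$, then $G(\cdot,x)$ is weakly increasing on $[a,p(x)]$, so $p^c(x)\ge p(x)$.
- If $p(x)>\sigma$, then $\sigma$ is a crossing point, and (20) gives $p^c(x)\ge\sigma$.

Either way $p^c(x)\ge v$. Hence $X^c(v)\le X(v)$.

Apply the monotonicity properties of $w$. Outside a null set of types that does not depend on $c$,
$$c\le z(v)\ \Rightarrow\ D^c(v)\ge Q(v),\qquad c\ge z(v)\ \Rightarrow\ D^c(v)\le Q(v).\tag{21}$$
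The first inequality is strict if $c<z(v)$ and $0<Q(v)<1$.

**Identifying the cutoffs.** Fix $c\ge0$, and write
$$E^c(\tau)=\sum_i\int_{\tau_i}^{b_i}(D_i^c-Q_i)\,dF_i-R(\tau),$$
where
$$R(\tau)=1-\prod_iF_i(\tau_i)-\sum_i\int_{\tau_i}^{b_i}Q_i\,dF_i\ \ge0.$$
Here $R(\tau)$ is the probability that some bidder is above his cutoff and no such bidder wins.

Let $\tau_i^\circ(c)=\inf\{v\in(a_i,b_i):z_i(v)>c\}$, with $\inf\varnothing=b_i$. Market clearing gives $R(\tau^\circ(c))=0$. By (21), the sum of integrals at $\tau^\circ(c)$ equals its upper bound $\sum_i\mathbb E(D_i^c-Q_i)_+$. So $\tau^\circ(c)$ maximizes $E^c$. Moreover, every maximizer $\tau$ satisfies
$$R(\tau)=0,\qquad\{D_i^c>Q_i\}\subseteq[\tau_i,b_i]\ \text{ for all }i.\tag{22}$$
Here and below, inclusions are up to null sets.

We claim that every maximizer $\tau$ also satisfies
$$\{z_i>c,\ Q_i>0\}\subseteq[\tau_i,b_i]\ \text{ for all }i.\tag{23}$$
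For types with $Q_i<1$, this follows from (22) and the strict form of (21).

Suppose that $\{z_i>c,\ Q_i=1\}$ has positive measure. It suffices to find $j\ne i$ with $D_j^c>Q_j$ on a set of positive measure. Then $\tau_j<b_j$ by (22). If a positive measure of types of $i$ below $\tau_i$ had $Q_i=1$, they would win even when $v_j>\tau_j$, contrary to $R(\tau)=0$.

To find $j$, note that $Q_j<1$ almost everywhere for all $j\ne i$, because bidder $i$ has a positive measure of types who always win. There are three cases.

1. Suppose that $c\ge\ell$. By (17), some $j\ne i$ has $z_j>c$ on a set of positive measure. On this set $Q_j>0$ by (19), so the strict form of (21) applies.

2. Suppose that $c<\ell$ and that some $j\ne i$ wins with positive probability. Since $z_j\ge\ell>c$, the strict form of (21) applies on $\{Q_j>0\}$.

3. Suppose that $c<\ell$ and that no $j\ne i$ wins with positive probability. Since $\ell>0$, the good is almost surely sold, and so it goes to $i$. By independence, $\sup z_j\le\inf z_i=\ell$ for all $j\ne i$. Then (17) gives $z=(\ell,\dots,\ell)$, and (21) gives $D_i^c=1$ almost everywhere. If $D_j^c=0$ almost everywhere for all $j\ne i$, then $(c,\dots,c)$ would clear the market. By Lemma 3, it would be a smaller constant minimizer, contrary to our choice of $z$. Hence some $j\ne i$ has $D_j^c>0=Q_j$ on a set of positive measure.

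This proves (23).

If $c>\ell$, then (19) and (23) show that every maximizer is at most $\tau^\circ(c)$. Also $\tau_i^\circ(c)>a_i$ for all $i$, by (17). Thus $\tau(c)=\tau^\circ(c)$.

If $c<\ell$, the good is almost surely sold. By independence, some bidder $i$ must then have $Q_i>0$ almost everywhere. By (23), every maximizer has $\tau_i=a_i$. Our convention gives $\tau(c)=(a_1,\dots,a_n)=\tau^\circ(c)$.

So $\tau(c)=\tau^\circ(c)$ for all $c\ne\ell$. It follows that (7) is well defined and that $\beta_i(v)=z_i(v)$ at every interior continuity point of $z_i$. Monotonicity of $\beta_i$ is immediate from (7). If $c\ge\max_jb_j$, all demands vanish and $\tau(c)=(b_1,\dots,b_n)$. Hence $\beta_i\le\max_jb_j$.

Since $\beta=z$ almost everywhere, $\beta$ minimizes $\Phi$. Lemma 3 gives part (a). Taking $c=z_i(v)$ in (21) gives part (b).

**Uniqueness.** An optimal mechanism has revenue $\Phi(\beta)$. So every inequality in the proof of Lemma 1 is an equality for $z=\beta$.

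First, $\sum_i\beta_iW_i=\max_i\beta_i$ almost surely.

Second, for each bidder, equality in (14) gives $U(a)=0$ and, by Lemma 2, $\tilde p=p^\beta$ almost everywhere. Hence $X=X^\beta$ almost everywhere. By (13), $T-V(X,\beta)=\varphi^*$ almost everywhere.

Third, equality in (2) makes $t-\beta(v)W$ almost surely constant given $v$, for almost every $v$. This constant is $\varphi^*(v)$, which proves (8).

With these payments, (1) gives $\mathbb E[W\mid v]=w(X(v),\beta(v))=Q^*(v)$ almost everywhere. This proves part (c). ∎

### A.6 Proofs of Corollaries 1 and 2

If $n=1$, then $E^c(\tau)=\int_\tau^b(D^c-1)\,dF\le0$. So $\tau(c)=b$ and $\beta=0$. It follows that $Q^*=X^0$, that the fee is $\int_0^{X^0(v)}m(y,p^0(y))\,dy$, and that revenue is $\Pi(0)$. The incentive argument in Section A.4 shows that type $v$ weakly prefers ticket $X^0(v)$ to every ticket in $[0,1]$. This proves Corollary 1.

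For Corollary 2, divide (11) by $f(p)$. The result is strictly decreasing in $p$ for $p>c$. So for $v\in(a,b)$ with $v>c$, we have $p^c(x)<v$ if and only if (11) is negative at $p=v$. This condition reads
$$\frac{1-q}{\omega}+\frac q{1+\omega}>rh(v),\qquad\text{or equivalently}\qquad q<(1+\omega)(1-rh(v)\omega).$$
Since $q=w(x,c)$ is an increasing bijection of $x$, (3) gives the formula.

The resulting demand is continuous on $(a,b)$, since it vanishes both for $v\le c$ and for $v$ just above $c$. The last claim is the first-order condition for (6) with respect to $\tau_i$. ∎

### A.7 Proof of Theorem 2

By Lemma 3, the optimal revenue is $\min_z\Phi(z)$.

**Part (a).** Express a cost schedule as a function $\zeta$ of the quantile $\theta=F(v)$. For fixed $\zeta$, the expected maximum does not depend on $F$, and
$$\Pi=\int_0^1\max_{\theta\in[0,1]}\Big[(1-\theta)\,m(x,F^{-1}(\theta))-\int_\theta^1m(x,\zeta(s))\,ds\Big]dx.$$
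This is weakly increasing in the quantile function $F^{-1}$. Minimizing over cost schedules proves (a).

**Part (b).** It suffices to show that $\Pi(z)$ is weakly increasing in $r$ for each fixed $z$. Let $p=p^z$ be the price function for coefficient $r$. Define
$$L(x)=\exp\Big(r\int_0^xm(y,p(y))\,dy\Big),\qquad g(x)=\frac{L(x)e^{-rp(x)}}{1-x+xe^{-rp(x)}}.$$
Almost everywhere, $((1-x)L)'=-g$ and $(xL)'=e^{rp}g$. In particular, $g$ is a probability density on $[0,1]$.

Let $\xi$ have density $g$, and put $P=p(\xi)$. With $X=X^z(v)$,
$$e^{r\varphi^z(v)}=L(X)\big(1-X+Xe^{-rz(v)}\big)=\mathbb E_P\exp\big(r(P-z(v))\mathbf 1_{\{P<v\}}\big).\tag{24}$$

For $\hat r>r$, define $(\hat X,\hat T)$ by
$$(1-\hat X(v))e^{\hat r\hat T(v)}=\Pr(P\ge v),\qquad \hat X(v)e^{\hat r\hat T(v)}=\mathbb E_P\big[e^{\hat rP}\mathbf 1_{\{P<v\}}\big].$$
With coefficient $\hat r$, the certainty equivalent of type $v$ from reporting $v'$ is
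$$-\frac1{\hat r}\log\mathbb E_P\exp\big(-\hat r(v-P)\mathbf 1_{\{P<v'\}}\big).$$
This is maximized at $v'=v$, where it is nonnegative. So (IC) and (IR) hold, and (14) applies. Writing $\hat\Pi$ for $\Pi$ with coefficient $\hat r$, we obtain
$$\hat\Pi(z)\ge\mathbb E_v\,\frac1{\hat r}\log\mathbb E_P\exp\big(\hat r(P-z(v))\mathbf 1_{\{P<v\}}\big)\ge\mathbb E\varphi^z=\Pi(z).$$
The second inequality uses (24) and the fact that $r^{-1}\log\mathbb Ee^{rY}$ is weakly increasing in $r$ for any bounded random variable $Y$.

**Part (c).** Use the minimizer $z$ from Section A.5. If $\ell>0$, then some bidder $i$ has $Q_i>0$ almost everywhere, and so $D_i^\ell>0$ almost everywhere by (21). This is impossible, since $a_i=0$ and $D_i^\ell(v)=0$ for $v\le\ell$. Hence $\ell=0$.

For almost every $v$, (21) shows that $Q_i(v)>0$ implies $D_i^0(v)>0$. Conversely, if $Q_i(v)=0$, then $z_i(v)=0$ by (19), and so $D_i^0(v)=0$ by (21).

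By Lemma 2 and the continuity of $\Gamma_i^0$, the largest maximizer $p_i^0$ is right-continuous. Thus $D_i^0(v)>0$ if and only if $v>p_i^0(0)=\rho_i$.

Finally, for $\hat r>r$, the ratios $(1-e^{-\hat rp})/(1-e^{-rp})$ and $(1-e^{-rp})/p$ are strictly decreasing in $p>0$. Multiplying a positive objective by a positive, strictly decreasing function moves every maximizer weakly below every original maximizer. This gives both comparisons. ∎
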